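\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\defe}{\operatorname{def}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{Pointwise stability and non-approximability of Thompson groups in Schatten norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Thompson's groups $F$, $T$ and $V$ cannot be approximated by finite-dimensional unitary groups in the Frobenius norm, nor in any Schatten $p$-norm with $1\le p<\infty$, and that $F'$, $T$ and $V$ are pointwise stable in all of these norms. We also exhibit a finitely presented solvable group that is not approximable in any of them. The proofs use neither property (T) nor cohomology. They rest on a dimension-free inequality for almost commuting pairs of matrices. As further applications, sofic and hyperlinear approximations of $F$ with error $\eps$ have size at least $\exp(K\eps^{-1/3})$, and $F$ embeds into no Cremona group.
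\end{abstract}

\section{Introduction}

Fix $1\le p<\infty$ and equip each unitary group $U(d)$ with the unnormalized Schatten norm $\|x\|_p=(\Tr|x|^p)^{1/p}$. The case $p=2$ is the Frobenius norm. Given a countable group, one can ask whether unitary matrices imitate its multiplication table up to small errors, and whether every such imitation comes from a representation. This paper concerns the \emph{pointwise} form of these problems, in which only finitely many products are tested at a time.

\begin{definition}
An \emph{asymptotic homomorphism} of $\Gamma$ is a sequence of maps $\phi_n:\Gamma\to U(d_n)$ such that $\|\phi_n(gh)-\phi_n(g)\phi_n(h)\|_p\to0$ for all $g,h\in\Gamma$.

The group $\Gamma$ is \emph{$p$-approximable} if it has an asymptotic homomorphism such that $\liminf_n\|\phi_n(g)-1\|_p>0$ for all $g\ne1$. It is \emph{$p$-stable} if for every asymptotic homomorphism there are homomorphisms $\psi_n:\Gamma\to U(d_n)$ with $\|\phi_n(g)-\psi_n(g)\|_p\to0$ for all $g$.
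\end{definition}

Frobenius approximability is one of the basic approximation properties of groups, alongside soficity, hyperlinearity and the MF property \cite{thom}. Groups without it were first found by De Chiffre, Glebsky, Lubotzky and Thom \cite{DGLT}, and Lubotzky and Oppenheim treated $1<p<\infty$ \cite{LO}. Their examples are central extensions of $p$-adic lattices, and the proofs use higher analogues of property (T). Recently Sauer and Schesler proved that the Brin--Thompson groups $nV$ have property (T) for large $n$. In an appendix to their paper, Fournier-Facio deduced that those groups are not $p$-approximable for any $p<\infty$ \cite{SS}.

The classical Thompson groups lie outside the reach of these arguments, since they have the Haagerup property \cite{farley}. Fournier-Facio and Rangarajan proved that they are \emph{uniformly} stable, and not uniformly approximable, for all submultiplicative norms \cite{FFR}. They left the pointwise problems open, recalling that $T$ and $V$ were considered likely counterexamples. Since then, Chaudkhari, Juschenko and Muliarchyk have shown that $F$, $T$ and $V$ are sofic, hence hyperlinear \cite{CJM}. Our main result is that in Schatten norms the answer is the opposite one.

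\begin{theorem}[Section \ref{s:thompson}]\label{thm:main}
Let $1\le p<\infty$. Thompson's groups $F$, $F'$, $T$ and $V$ are not $p$-approximable. Every asymptotic homomorphism of $F'$, $T$ or $V$ converges pointwise to the identity, so these three groups are $p$-stable.
\end{theorem}

The obstruction is located in $F$, so it passes to a large class of groups.

\begin{corollary}\label{cor:overgroups}
Let $\Gamma$ be a countable group containing $F$, and let $1\le p<\infty$. Then $\Gamma$ is not $p$-approximable. If $\Gamma$ is simple, then it is $p$-stable.
\end{corollary}

For example, both conclusions hold for the simple groups $nV$ \cite{brin}, for every $n\ge1$.

We deduce these statements from a quantitative criterion. Given a finite presentation $\langle S\mid R\rangle$ and a homomorphism $\phi:\FF(S)\to U(d)$ from the free group, put
\[
\defe_p(\phi):=\max_{r\in R}\|\phi(r)-1\|_p .
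\]
As in \cite{FFR}, the relevant structure is a family of commuting conjugates, such as the one in a lamplighter.

\begin{theorem}[Section \ref{s:lamp}]\label{thm:criterion}
Let $\Gamma=\langle S\mid R\rangle$ be a finitely presented group with Dehn function $O(n^k)$, where $k\ge1$. Suppose that $a,b,g\in\Gamma$ satisfy:
\begin{enumerate}
\item $\langle a,b\rangle$ commutes with $g^i\langle a,b\rangle g^{-i}$ for every $i\ge1$;
\item $a$, $b$ and $g$ belong to the normal closure $\Lambda$ of $[a,b]$.
\end{enumerate}
Then for every $1\le p<\infty$ and every word $w$ representing an element of $\Lambda$, there is a constant $K$ such that
\[
\|\phi(w)-1\|_p\le K\,\eps\,\log^{k+1}(2+\eps),\qquad \eps=\defe_p(\phi),
\]
for all $d$ and all homomorphisms $\phi:\FF(S)\to U(d)$.
\end{theorem}

For $\eps\le1$ the estimate is linear, and this gives stability of $T$ and $V$ with a linear estimate. The second hypothesis forces $\Lambda$ to be perfect. However, the inequality behind the theorem also applies to solvable groups.

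\begin{theorem}[Section \ref{s:solvable}]\label{thm:solvable}
There is a finitely presented solvable group of derived length $3$ which is not $p$-approximable for any $1\le p<\infty$.
\end{theorem}

We know of no earlier amenable example. By contrast, all amenable groups are sofic, and they are approximable in the operator norm by the theorem of Tikuisis, White and Winter \cite{TWW}.

Since Theorem \ref{thm:criterion} also holds for large defects, it gives information about normalized metrics.

\begin{corollary}[Section \ref{s:profile}]\label{cor:profile}
Fix a finite presentation $\langle S\mid R\rangle$ of $F$ and a word $w$ representing a non-trivial element of $F'$. There is $K>0$ such that the following holds for all small $\eps>0$. Let $\phi$ be a homomorphism from $\FF(S)$ to $U(d)$ with the normalized Hilbert--Schmidt metric, or to $\operatorname{Sym}(d)$ with the normalized Hamming metric. If $\phi(r)$ is $\eps$-close to the identity for all $r\in R$, and $\phi(w)$ is at distance at least $1/2$ from it, then
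\[
d\ge\exp(K\eps^{-1/3}).
\]
\end{corollary}

Together with a theorem of Cornulier \cite{cornulier}, this has a geometric consequence.

\begin{corollary}\label{cor:cremona}
Thompson's group $F$ does not embed into the Cremona group $\operatorname{Bir}(\mathbb P^n_{\mathbf k})$, for any $n$ and any field $\mathbf k$.
\end{corollary}

The closest precedent for our method is due to Slofstra \cite{slofstra}. He constructed a finitely presented group with a central involution, in which many anticommutation relations can be derived at polynomial cost. He deduced a lower bound of the form $\exp(\eps^{-c})$ on the dimension of its approximations. When a central involution is available, this mechanism also obstructs Schatten approximation. Theorem \ref{thm:solvable} realizes it inside a variant of Abels' group \cite{abels}.

The group $F$ has no torsion and no centre. In place of finite subgroups we use an operator inequality (Proposition \ref{prop:key}), which bounds the overlap of many almost commuting non-abelian pairs. Its proof is inspired by lower bounds for quantum random access codes \cite{nayak,BRW} and their use in dimension tests \cite{CRSV}. We play it against the classical displacement estimate for conjugation-invariant norms (see \cite{BIP}).

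Our results do not concern the operator norm. They also depend on the cost of deriving relations, which plays no role in the uniform theory. This suggests the following problem.

\begin{question}
Let $\Gamma$ be a finitely presented simple group containing $H\wr\Z$, with $H$ non-abelian. Can $\Gamma$ be $p$-approximable for some $p<\infty$?
\end{question}

By Theorem \ref{thm:criterion}, such a group could not have polynomial Dehn function.

\medskip
\noindent\textbf{Conventions:} The exponent $1\le p<\infty$ is fixed, and $\|\cdot\|$ is the operator norm. We set $[a,b]=a^{-1}b^{-1}ab$. The notation $X\lesssim Y$ means $X\le KY$, where $K$ may depend on $p$, on a presentation and on finitely many fixed words, but not on $d$, $\phi$ or the number $N$ of conjugates under consideration.

\medskip
\noindent\textbf{Outline:} Section \ref{s:prelim} collects elementary facts, and Section \ref{s:key} proves the operator inequality. We apply it to commuting conjugates in Section \ref{s:lamp}, to Thompson groups in Section \ref{s:thompson}, and to a solvable group in Section \ref{s:solvable}. Section \ref{s:sharp} discusses sharpness, and Section \ref{s:profile} treats normalized metrics.

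\section{Schatten norms and negligible elements}\label{s:prelim}

We use H\"older's inequality for Schatten norms freely. In particular, $\|xyz\|_p\le\|x\|\|y\|_p\|z\|$, and if $P$ is a projection of rank $m$ then
\begin{equation}\label{eq:rank}
|\Tr(PE)|\le m^{1-1/p}\|E\|_p .
\end{equation}
For matrices $x,y$ we write
\[
\kappa(x,y):=\|xy-yx\|_p .
\]
If $y_1,\dots,y_n$ are contractions, then $\kappa(x,y_1\cdots y_n)\le\sum_i\kappa(x,y_i)$. If $U,U'$ are unitaries, then $\kappa(x,U^*)=\kappa(x,U)$ and $\kappa(U,U')=\|[U,U']-1\|_p$.

Let $\Gamma=\langle S\mid R\rangle$ be a finite presentation. If $w\in\FF(S)$ is trivial in $\Gamma$, then $\Area(w)$ is the least number of conjugates of elements of $R^{\pm1}$ whose product is $w$. The Dehn function is the largest area of such a word of length at most $n$. Unitary invariance gives
\begin{equation}\label{eq:area}
\|\phi(w)-1\|_p\le\Area(w)\,\defe_p(\phi).
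\end{equation}

\begin{definition}
Let $\nu\ge0$. An element of $\Gamma$ is \emph{$\nu$-negligible} if it is represented by a word $w$ such that
\[
\|\phi(w)-1\|_p\lesssim\eps\log^\nu(2+\eps),\qquad\eps=\defe_p(\phi),
\]
for all $d$ and all homomorphisms $\phi:\FF(S)\to U(d)$.
\end{definition}

\begin{lemma}\label{lem:negligible}
\begin{enumerate}
\item The definition does not depend on $w$, and the $\nu$-negligible elements form a normal subgroup.
\item Homomorphisms between finitely presented groups preserve $\nu$-negligibility.
\item Let $\gamma\in\Gamma$ be $\nu$-negligible, let $h:\Gamma\to\Gamma_1$ be a homomorphism to a countable group, and let $(\phi_n)$ be an asymptotic homomorphism of $\Gamma_1$. Then $\|\phi_n(x)-1\|_p\to0$ for every $x$ in the normal closure of $h(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 follows from \eqref{eq:area} and unitary invariance. For Item 2, lift the homomorphism to the free groups. By \eqref{eq:area}, precomposing with the lift increases defects by at most a constant factor.

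For Item 3, define $\psi_n:\FF(S)\to U(d_n)$ by $\psi_n(s)=\phi_n(h(s))$ for $s\in S$. Induction on the length of $w$ shows that $\|\psi_n(w)-\phi_n(h(w))\|_p\to0$ for every word $w$. Hence $\defe_p(\psi_n)\to0$, and so $\|\phi_n(h(\gamma))-1\|_p\to0$. Finally, the elements $x$ with $\|\phi_n(x)-1\|_p\to0$ form a normal subgroup.
\end{proof}

\begin{lemma}\label{lem:log}
If $\delta,\eps\ge0$ and $\delta\lesssim\eps\log^\nu(2+\delta)$, then $\delta\lesssim\eps\log^\nu(2+\eps)$.
\end{lemma}

\begin{proof}
This is clear for $\delta\le1$. For $\delta\ge1$ we have $\log^\nu(2+\delta)\lesssim\sqrt\delta$. So $\delta\lesssim\eps^2$, and therefore $\log(2+\delta)\lesssim\log(2+\eps)$.
\end{proof}

\section{An inequality for almost commuting pairs}\label{s:key}

If $N$ commuting non-abelian matrix algebras generate an algebra acting irreducibly on $\mathbb C^d$, then $d\ge2^N$. We need a version of this fact that tolerates errors, and in which $d$ is replaced by a Schatten norm. The first ingredient is a standard form of the non-commutative Khintchine inequality \cite{TJ}, whose short proof we recall.

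\begin{lemma}\label{lem:khintchine}
Let $x_1,\dots,x_N$ be self-adjoint contractions with $\|x_i\|_p\le D$, and let $\sigma_1,\dots,\sigma_N$ be independent uniform signs. Then
\[
\EE\Big\|\sum_i\sigma_ix_i\Big\|\le4\sqrt{pN\log(2+D)} .
\]
\end{lemma}

\begin{proof}
Put $X=\sum_i\sigma_ix_i$ and $q=\lceil p\log(2+D)\rceil$. Then $p\le2q\le5p\log(2+D)$, and $\Tr x_i^{2q}\le D^p\le e^q$. In the expansion of $\EE\Tr X^{2q}$, a term survives only if every index occurs an even number of times. There are at most $(2q-1)!!\,N^q\le(2qN)^q$ such terms, and each has modulus at most $e^q$ by H\"older's inequality. Thus $\EE\|X\|\le(\EE\Tr X^{2q})^{1/2q}\le\sqrt{2eqN}$. We conclude since $5e<16$.
\end{proof}

\begin{proposition}\label{prop:key}
Let $x_1,\dots,x_N$ be self-adjoint matrices with $\|x_i\|\le1/4$ and $\|x_i\|_p\le D$. Let $U_1,\dots,U_N$ be unitaries, and put $z_i=x_i-U_i^*x_iU_i$. Suppose that for all $i<j$,
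\[
\kappa(x_i,U_j),\quad\kappa(x_i,z_j),\quad\kappa(z_j^2,U_i),\quad\kappa(z_j^2,z_i)\quad\text{are at most }\eta .
\]
Then there is a self-adjoint matrix $E$ with $\|E\|_p\le6N^2\eta$ such that
\[
\sum_{i=1}^Nz_i^2\le8\sqrt{pN\log(2+D)}\cdot1+E .
\]
\end{proposition}

\begin{proof}
Since $\|z_i\|\le1/2$, we may put $M_i^\pm=((1\pm z_i)/2)^{1/2}$. Define
\[
\Phi_i^\pm(y)=M_i^\pm\,y\,M_i^\pm+M_i^\mp\,U_i^*yU_i\,M_i^\mp .
\]
These maps are positive and unital, because $(M_i^+)^2+(M_i^-)^2=1$. Write $\Phi_i^\pm=\Psi_i\pm\Delta_i$, so that
\begin{align*}
\Psi_i(y)&=\tfrac12\sum_\pm M_i^\pm(y+U_i^*yU_i)M_i^\pm,\\
\Delta_i(y)&=\tfrac12\sum_\pm\pm M_i^\pm(y-U_i^*yU_i)M_i^\pm .
\end{align*}
The matrices $M_i^\pm$ commute with $z_i$, and therefore
\begin{equation}\label{eq:delta}
\Delta_i(x_i)=z_i^2/2,\qquad\|\Delta_i(y)\|_p\le2\|y\|_p .
\end{equation}

The map $y\mapsto\sum_\pm M_i^\pm yM_i^\pm$ is a contraction for the operator norm. It is symmetric for the trace pairing, so it is a contraction for $\|\cdot\|_1$, and by interpolation for $\|\cdot\|_p$. Hence $\Psi_i$ is a contraction for $\|\cdot\|_p$ as well.

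Expand $\sqrt{1+z}=\sum_l c_lz^l$. Then $\sum_l l|c_l|2^{-(l-1)}=1/\sqrt2$, which gives $\kappa(y,M_i^\pm)\le\frac12\kappa(y,z_i)$ for every matrix $y$. Since
\[
\sum_\pm M_i^\pm yM_i^\pm-y=\sum_\pm M_i^\pm(yM_i^\pm-M_i^\pm y),
\]
we obtain
\[
\|\Psi_i(y)-y\|_p\le\tfrac12\kappa(y,U_i)+\kappa(y,z_i).
\]
By hypothesis, then, $\Psi_j$ moves $x_i$ by at most $3\eta/2$ when $j>i$, and it moves $z_i^2$ by at most $3\eta/2$ when $j<i$. Put
\[
y_i=\Psi_1\cdots\Psi_{i-1}\,\Delta_i\,\Psi_{i+1}\cdots\Psi_N(x_i).
\]
Telescoping, and using \eqref{eq:delta} and the contractivity of the $\Psi_j$, we find
\[
\|y_i-z_i^2/2\|_p\le3(N-i)\eta+\tfrac34(i-1)\eta\le3N\eta .
\]
So $E:=\sum_i(z_i^2-2y_i)$ is self-adjoint and satisfies $\|E\|_p\le6N^2\eta$.

Now let $\sigma_1,\dots,\sigma_N$ be independent uniform signs. Since $\Phi_j^{\sigma_j}=\Psi_j+\sigma_j\Delta_j$, independence gives
\[
\sum_iy_i=\EE\Big[\Phi_1^{\sigma_1}\cdots\Phi_N^{\sigma_N}\Big(\sum_i\sigma_ix_i\Big)\Big].
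\]
Each composition $\Phi_1^{\sigma_1}\cdots\Phi_N^{\sigma_N}$ is positive and unital. Hence the right-hand side is at most $\EE\|\sum_i\sigma_ix_i\|\cdot1$, and Lemma \ref{lem:khintchine} completes the proof.
\end{proof}

The maps $\Phi_i^\pm$ need not preserve the trace, and their compositions can amplify Schatten norms exponentially. Averaging over the signs replaces all but one of them by a contraction. This is why the error term is only polynomial in $N$.

\begin{corollary}\label{cor:pairs}
Let $A_i,B_i$, for $1\le i\le N$, be unitaries with $\|A_i-1\|_p\le D$. Suppose that $\kappa(Y,Y')\le\eta$ whenever $Y\in\{A_i,B_i\}$, $Y'\in\{A_j,B_j\}$ and $i\ne j$. Then
\[
\sum_{i=1}^N\big|[A_i,B_i]-1\big|^2\le K_0\sqrt{N\log(2+D)}\cdot1+E,\qquad\|E\|_p\le K_0N^2\eta,
\]
where $E$ is self-adjoint and $K_0$ depends only on $p$.
\end{corollary}

\begin{proof}
Write $A_i-1=8(x_i+\sqrt{-1}\,x_i')$ with $x_i,x_i'$ self-adjoint. Both have operator norm at most $1/4$ and $p$-norm at most $D$. Let $z_i,z_i'$ be the corresponding matrices from Proposition \ref{prop:key}, with $U_i=B_i$. All matrices with index $i$ are fixed polynomials in $A_i^{\pm1}$ and $B_i^{\pm1}$. So the proposition applies to both families, with an absolute multiple of $\eta$. Moreover
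\[
A_i(1-[A_i,B_i])=A_i-B_i^*A_iB_i=8(z_i+\sqrt{-1}\,z_i'),
\]
so $|[A_i,B_i]-1|^2\le128(z_i^2+z_i'^2)$. Sum over $i$.
\end{proof}

\section{Commuting conjugates}\label{s:lamp}

We now prove Theorem \ref{thm:criterion}. Corollary \ref{cor:pairs} will produce many conjugates of $[a,b]$ that act on almost orthogonal subspaces. Their product is then far from the identity, whereas the displacement by $g$ keeps it close.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Represent $a,b,g$ by words with the same names, and let $c$ be the word $[a,b]$. Given $\phi$, let $A,B,G,C$ be the images of $a,b,g,c$, and put
\[
\eps=\defe_p(\phi),\qquad\delta=\|C-1\|_p .
\]
By Lemmas \ref{lem:negligible} and \ref{lem:log}, it suffices to prove
\begin{equation}\label{eq:goal}
\delta\lesssim\eps\log^{k+1}(2+\delta).
\end{equation}

By the second hypothesis there is $K\ge1$ such that, in the free group, each of $a,b,g$ is a product of at most $K$ conjugates of $c^{\pm1}$ and at most $K$ conjugates of elements of $R^{\pm1}$. So for $Y\in\{A,B,G\}$ and $r\in\{p,2p\}$,
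\begin{equation}\label{eq:closure}
\|Y-1\|_r\le K\big(\|C-1\|_r+\defe_r(\phi)\big).
\end{equation}
We may assume that $\delta>16K^2\eps$, since otherwise \eqref{eq:goal} holds. In particular $\|Y-1\|_p\le2K\delta$ for $Y\in\{A,B,G\}$.

\medskip
\emph{Step 1: the effective rank of $C-1$.}
A matrix of operator norm at most $2$ satisfies $\|x\|_{2p}^2\le2\|x\|_p$, so $\defe_{2p}(\phi)^2\le2\eps$. By H\"older's inequality and \eqref{eq:closure},
\[
\delta=\kappa(A-1,B-1)\le2\|A-1\|_{2p}\|B-1\|_{2p}\le4K^2\|C-1\|_{2p}^2+8K^2\eps .
\]
Hence $\delta\le8K^2\|C-1\|_{2p}^2$.

Put $t=1/(16K^2)$. Let $P$ be the spectral projection of $C$ for the eigenvalues $\lambda$ with $|\lambda-1|>t$, and let $m$ be its rank. Splitting the eigenvalues accordingly gives
\[
\delta^p\le(8K^2)^p\sum_\lambda|\lambda-1|^{2p}\le(8K^2)^p(t^p\delta^p+4^pm)=2^{-p}\delta^p+(32K^2)^pm .
\]
Therefore
\begin{equation}\label{eq:m}
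m\ge1\qquad\text{and}\qquad\delta\le64K^2m^{1/p}.
\end{equation}

\medskip
\emph{Step 2: almost disjoint conjugates.}
Let $s\ge2$ be an integer depending only on $K$ and $p$, to be specified in Step 4. Put $\theta=t^2/(16s^4)$ and
\[
N=\lceil K_1\log(2+\delta)\rceil ,
\]
where the constant $K_1$ is so large that $N\ge s$ and $K_0\sqrt{N\log(2+2K\delta)}\le\theta N$.

For $y,y'\in\{a,b\}$ and $1\le|l|\le2N$, the word $[y,g^ly'g^{-l}]$ is trivial in $\Gamma$ and has length $\lesssim N$. By \eqref{eq:area}, there is $\eta\lesssim N^k\eps$ such that
\begin{equation}\label{eq:eta}
\kappa(G^lYG^{-l},G^{l'}Y'G^{-l'})\le\eta\qquad\text{for }Y,Y'\in\{A,B\},\quad1\le|l-l'|\le2N .
\end{equation}
For $1\le i\le N$, let $A_i,B_i,C_i,P_i$ be the conjugates of $A,B,C,P$ under $x\mapsto G^{2i}xG^{-2i}$. Corollary \ref{cor:pairs} gives
\begin{equation}\label{eq:sum}
\sum_{j=1}^N|C_j-1|^2\le\theta N\cdot1+E,\qquad\|E\|_p\lesssim N^{k+2}\eps .
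\end{equation}

If $\|E\|_p>\theta Nm^{1/p}$ or $9s^2\eta>\delta$, then $\delta\lesssim N^{k+1}\eps$ by \eqref{eq:m}, which is \eqref{eq:goal}. We assume from now on that
\begin{equation}\label{eq:assume}
\|E\|_p\le\theta Nm^{1/p}\qquad\text{and}\qquad9s^2\eta\le\delta,
\end{equation}
and derive a contradiction.

Take the trace of \eqref{eq:sum} against $P_i$. By \eqref{eq:rank} and \eqref{eq:assume},
\[
\sum_j\|(C_j-1)P_i\|_2^2\le2\theta Nm\qquad\text{for every }i .
\]
So the average of $\|(C_j-1)P_i\|_2^2$ over the pairs $i\ne j$ is at most $4\theta m$. Averaging over subsets, we find $I\subset\{1,\dots,N\}$ with $|I|=s$ and
\begin{equation}\label{eq:disjoint}
\sum_{i,j\in I,\ i\ne j}\|(C_j-1)P_i\|_2^2\le4s^2\theta m=\frac{t^2m}{4s^2}.
\end{equation}
Let $W=\prod_{i\in I}C_i$. Here and below, products are taken in increasing order of the indices.

\medskip
\emph{Step 3: $W$ is far from the identity.}
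Fix $i\in I$ and write $W=W'C_iW''$. Since $C_i$ commutes with $P_i$,
\[
(W-C_i)P_i=W'C_i(W''-1)P_i+(W'-1)P_iC_i .
\]
Telescoping $W'-1$ and $W''-1$, and using \eqref{eq:disjoint}, we get
\[
\|(W-C_i)P_i\|_2\le\sum_{j\in I\setminus\{i\}}\|(C_j-1)P_i\|_2\le t\sqrt m/2 .
\]
As $\|(C_i-1)P_i\|_2\ge t\sqrt m$, it follows that $\|(W-1)P_i\|_2\ge t\sqrt m/2$. So $Q=\sum_{i\in I}P_i$ satisfies
\[
\Tr(|W-1|^2Q)\ge t^2sm/4 .
\]

We have $\Tr Q=sm$. Also $t^2P_j\le|C_j-1|^2$, so \eqref{eq:disjoint} gives $\sum_{i\ne j}\Tr(P_iP_j)\le m$, and hence $\Tr Q^2\le2sm$. Let $\Pi$ be the spectral projection of $|W-1|^2$ for the eigenvalues larger than $t^2/8$, and let $\ell$ be its rank. Then $|W-1|^2\le t^2/8+4\Pi$. By the Cauchy--Schwarz inequality,
\[
t^2sm/4\le t^2sm/8+4\sqrt{2sm\ell}.
\]
Thus $\ell\ge t^4sm/2048$. Using \eqref{eq:m}, we conclude that
\begin{equation}\label{eq:lower}
\|W-1\|_p\ge(t/3)\,\ell^{1/p}\ge K_2\,s^{1/p}\delta,
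\end{equation}
where $K_2>0$ depends only on $K$ and $p$.

\medskip
\emph{Step 4: $W$ is close to the identity.}
Put $\bar A=\prod_{i\in I}A_i$ and $\bar B=\prod_{i\in I}B_i$. Both $W$ and $[\bar A,\bar B]$ are products of the same $4s$ letters $A_i^{\pm1},B_i^{\pm1}$, and the four letters with a given index occur in the same order. One passes from one product to the other by at most $8s^2$ exchanges of adjacent letters with different indices. So \eqref{eq:eta} gives
\[
\|W-1\|_p\le\kappa(\bar A,\bar B)+8s^2\eta .
\]

The factors of $G\bar AG^*$ are conjugates of $A$ by odd powers of $G$, and the factors of $\bar B$ are conjugates of $B$ by even powers. So \eqref{eq:eta} also gives $\kappa(G\bar AG^*,\bar B)\le s^2\eta$. Therefore
\[
\kappa(\bar A,\bar B)\le2\|\bar A-G\bar AG^*\|_p+s^2\eta\le4\|G-1\|_p+s^2\eta .
\]
By \eqref{eq:assume}, we obtain $\|W-1\|_p\le8K\delta+9s^2\eta\le9K\delta$. If $s$ was chosen with $K_2s^{1/p}>9K$, this contradicts \eqref{eq:lower}.
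\end{proof}

\section{Thompson groups}\label{s:thompson}

We use the following facts, for which we refer to \cite{CFP}. The groups $F\le T\le V$ are finitely presented, and $T$ and $V$ are simple. The group $F$ consists of the increasing piecewise linear homeomorphisms of $[0,1]$ with finitely many dyadic breakpoints and slopes in $2^\Z$. Its derived subgroup $F'$ is simple, consists of the elements that are trivial near both endpoints, and contains a copy of $F$. We also need Guba's theorem that the Dehn function of $F$ is quadratic \cite{guba}.

\begin{theorem}\label{thm:F}
Every element of $F'$ is $3$-negligible in $F$. Every element of $T$ or $V$ is $3$-negligible in that group.
\end{theorem}

\begin{proof}
The elements of $F$ supported in $[1/4,1/2]$ form a copy of $F$ inside $F'$. Choose two of them, $a$ and $b$, that do not commute. Choose $g\in F'$ with $g(1/4)>1/2$. Then $g^i(1/4)>1/2$ for all $i\ge1$, so $\langle a,b\rangle$ and $g^i\langle a,b\rangle g^{-i}$ have disjoint supports and commute. Since $F'$ is simple, it is the normal closure of $[a,b]$. So Theorem \ref{thm:criterion} applies with $k=2$.

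The statement for $T$ and $V$ follows from their simplicity and Items 1 and 2 of Lemma \ref{lem:negligible}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:overgroups}]
Let $\Gamma$ be a countable group containing $F$, and let $(\phi_n)$ be an asymptotic homomorphism of $\Gamma$. By Theorem \ref{thm:F} and Item 3 of Lemma \ref{lem:negligible}, we have $\|\phi_n(x)-1\|_p\to0$ for every $x$ in the normal closure of $F'$. So $\Gamma$ is not $p$-approximable.

If $\Gamma$ is simple, this normal closure is all of $\Gamma$. Then $(\phi_n)$ is pointwise close to the sequence of trivial representations, and $\Gamma$ is $p$-stable. The groups $F',T,V$ are simple and contain $F$.
\end{proof}

\section{A solvable example}\label{s:solvable}

Let $u$ be an indeterminate, put $f=1+u$, and consider the rings
\[
\OO_0=\FF_2[u,u^{-1}]\ \subset\ \OO=\FF_2[u,u^{-1},f^{-1}].
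\]
Abels' group $A_4(\OO)$ consists of the invertible upper triangular $4\times4$ matrices over $\OO$ whose first and last diagonal entries are $1$. We use two known results:
\begin{itemize}
\item The group $A_4(\OO)$ is finitely presented \cite{CT13} (see also \cite{rego}).
\item Baumslag's group $\OO\rtimes\Z^2$, where the generators of $\Z^2$ multiply by $u$ and $f$, is finitely presented and has polynomial Dehn function \cite{CT10,KR}.
\end{itemize}

Write $e_{ij}(r)$ for the elementary matrices, and put
\[
\alpha=\operatorname{diag}(u,1,1,1),\qquad\beta=\operatorname{diag}(1,f^{-1},1,1),\qquad a=e_{12}(1),\qquad b=e_{24}(1).
\]
In $A_4(\OO)\rtimes\langle\alpha\rangle$, conjugation acts on $e_{14}(\OO)$ through multiplication by powers of $u$. So the normal closure of $e_{14}(1)$ is $e_{14}(\OO_0)$, and the group
\[
\Sigma=\big(A_4(\OO)\rtimes\langle\alpha\rangle\big)\big/e_{14}(\OO_0)
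\]
is finitely presented. It is solvable of derived length at most $3$, because the unitriangular $4\times4$ group is metabelian.

Fix a finite presentation of $\Sigma$ and words representing $\alpha,\beta,a,b$. Define the words
\[
a_i=\beta^{-i}a\beta^i,\qquad b_i=\beta^{1-i}b\beta^{i-1},\qquad c=[a_0,b_0].
\]
They represent $e_{12}(f^{-i})$, $e_{24}(f^{i-1})$ and $e_{14}(f^{-1})$ respectively. Since $f^{-1}\notin\OO_0$ and $(u-1)f^{-1}=1$, the element $c$ is a non-trivial central involution of $\Sigma$.

\begin{lemma}\label{lem:relations}
There is $k\ge1$ such that, for $1\le i,j\le N$, the following words are trivial in $\Sigma$ and have area $\lesssim N^k$:
\[
a_i^2,\quad[c,a_i],\quad[c,b_i],\quad[a_i,b_i]c^{-1},\quad[a_i,a_j],\quad\text{and}\quad[a_i,b_j]\ \text{ for }i<j .
\]
\end{lemma}

\begin{proof}
The word $a_i^2$ is conjugate to $a^2$. In the free group we have $[a_i,b_i]=\beta^{-i}c\beta^i$. So the next three words have area $\lesssim N$, because $c$ commutes with $a$, $b$ and $\beta$.

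The subgroup $\langle a,\alpha,\beta\rangle$ is Baumslag's group. Hence a relation between these three letters has polynomially bounded area in $\Sigma$. This applies to $[a_i,a_j]$.

Finally, let $i<j$ and put $l=j-i-1\ge0$. The word $[a_i,b_j]$ is conjugate to $[\beta^la\beta^{-l},b]$. Expanding $(1+u)^l$ gives the relation
\[
\beta^la\beta^{-l}=\prod_{0\le n\le l,\ \binom ln\text{ odd}}\alpha^na\alpha^{-n}
\]
in Baumslag's group, and this relation has length $\lesssim N^2$. In $\Sigma$ we have $[\alpha,b]=1$ and $[a,b]=e_{14}(1)=1$. So $b$ can be moved past each of the at most $N$ factors at a cost $\lesssim N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:solvable}]
We show that $c$ is $(k+1)$-negligible. Then $\Sigma$ is not $p$-approximable, by Lemma \ref{lem:negligible}.

Let $\phi$ have defect $\eps$, and let $A_i,B_i,C$ be the images of $a_i,b_i,c$. Let $P$ be the spectral projection of $C$ for the eigenvalues with negative real part, and let $m$ be its rank. Comparing eigenvalues gives
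\[
\|C-(1-2P)\|_p\le\|C^2-1\|_p\lesssim\eps .
\]
So $\|C-1\|_p\lesssim m^{1/p}+\eps$. By Lemma \ref{lem:log}, it is enough to prove that $m^{1/p}\lesssim\eps\log^{k+1}(2+m^{1/p})$. We may assume that $m\ge1$.

Put $N=\lceil4096\,p\log(2+m^{1/p})\rceil$, and write $X\approx Y$ for $\|X-Y\|_p\lesssim N^k\eps$. By Lemma \ref{lem:relations}, for $1\le i,j\le N$ we have
\begin{gather*}
A_i\approx A_i^*,\qquad PA_i\approx A_iP,\qquad PB_i\approx B_iP,\qquad A_iA_j\approx A_jA_i,\\
B_i^*A_iB_i\approx A_i(1-2P),\qquad A_iB_j\approx B_jA_i\quad\text{if }i<j .
\end{gather*}
Set $x_i=P(A_i+A_i^*)P/8$ and $U_i=B_i$. Then $\|x_i\|\le1/4$ and $\|x_i\|_p\le m^{1/p}$. In the notation of Proposition \ref{prop:key},
\[
x_i\approx A_iP/4,\qquad z_i\approx A_iP/2,\qquad z_i^2\approx P/4 .
\]
The four hypotheses of that proposition therefore hold with $\eta\lesssim N^k\eps$. By the choice of $N$, we obtain
\[
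NP/4\le(N/8)\cdot1+E,\qquad\|E\|_p\lesssim N^{k+2}\eps .
\]
Take the trace against $P$ and use \eqref{eq:rank}. This gives $Nm/8\le m^{1-1/p}\|E\|_p$, so $m^{1/p}\lesssim N^{k+1}\eps$, as required.

The derived length of $\Sigma$ is exactly $3$, by Remark \ref{rem:metabelian} below.
\end{proof}

\section{Sharpness of the results}\label{s:sharp}

\begin{remark}\label{rem:metabelian}
Finitely generated metabelian groups are residually finite \cite{hall}. They are therefore $p$-approximable, using the regular representations of their finite quotients. So the derived length in Theorem \ref{thm:solvable} is optimal. That theorem also fails for $p=\infty$, by \cite{TWW}.
\end{remark}

\begin{remark}
The group $F$ itself is not $p$-stable for $p>1$. Voiculescu's pairs in $U(n)$ have commutator $e^{2\pi\sqrt{-1}/n}$, which is within $2\pi n^{1/p-1}$ of the identity in the $p$-norm. They stay far from commuting pairs even in the operator norm \cite{voiculescu}. Composing with $F\to\Z^2$ gives an asymptotic homomorphism of $F$. It is not close to any sequence of representations, since all finite-dimensional unitary representations of $F$ are trivial on $F'$.
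\end{remark}

\begin{remark}
Commuting conjugates alone do not obstruct pointwise approximation. Let $H$ be finite and non-abelian. Every finite part of the multiplication table of $H\wr\Z$ embeds in $H\wr(\Z/n\Z)$ for large $n$, so $H\wr\Z$ is $p$-approximable. As it is finitely generated and not residually finite, it is not $p$-stable (see \cite[Section 7]{FFR}). Thus the uniform stability of lamplighters proved in \cite{FFR} has no literal pointwise counterpart.
\end{remark}

\begin{remark}
The logarithmic factor in Theorem \ref{thm:criterion} cannot be removed. Without it, the estimate for $p=2$ would also hold in the normalized Hilbert--Schmidt norm, with the same constant. This would contradict the hyperlinearity of $F$ \cite{CJM}.
\end{remark}

\section{Approximations in normalized metrics}\label{s:profile}

\begin{proof}[Proof of Corollary \ref{cor:profile}]
Assume $\eps\le1/2$. In the unitary case, $\defe_2(\phi)\le\eps\sqrt d$ and $\|\phi(w)-1\|_2\ge\sqrt d/2$. Theorem \ref{thm:F} with $p=2$ gives
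\[
1\lesssim\eps\log^3(2+d).
\]

If a permutation $\tau$ moves exactly $n$ points, then its matrix satisfies $n\le\|\tau-1\|_1\le2n$. Indeed, $1-\tau$ has trace $n$, rank at most $n$ and norm at most $2$. So in the symmetric case, $\defe_1(\phi)\le2\eps d$ and $\|\phi(w)-1\|_1\ge d/2$. Theorem \ref{thm:F} with $p=1$ gives the same inequality as above. In both cases the result follows for small $\eps$.
\end{proof}

For comparison, the sofic approximations of $F$ in \cite{CJM} act on $n^{2n}$ points, with error of order $1/n$. So the smallest size of a sofic approximation with error $\eps$ lies between $\exp(K\eps^{-1/3})$ and $\exp(K'\eps^{-1}\log(1/\eps))$.

\begin{proof}[Proof of Corollary \ref{cor:cremona}]
Cornulier proved that Cremona groups have polynomial sofic profile \cite{cornulier}. This means that for every finite subset $X$ containing the identity, there are maps $X\to\operatorname{Sym}(d)$, with $d$ bounded by a polynomial in $1/\eps$, which respect products in $X$ up to Hamming distance $\eps$ and keep distinct elements at distance at least $1-\eps$.

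Suppose that $F$ embeds into a Cremona group. Let $X$ contain the images of the generators, their inverses, and all prefixes of $w$ and of the relators. Restricting the maps above to the generators gives homomorphisms $\FF(S)\to\operatorname{Sym}(d)$. They send each relator within $O(\eps)$ of the identity, and $w$ to distance at least $1-O(\eps)$ from it. Since $d$ is polynomial in $1/\eps$, this contradicts Corollary \ref{cor:profile}.
\end{proof}

\end{document}
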